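\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\eps}{\varepsilon}
\newcommand{\RRe}{\operatorname{Re}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
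\renewcommand{\div}{\operatorname{div}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title{The optimal $L^p$-range for elliptic operators\\ with complex or matrix coefficients,\\ and a converse to the De~Giorgi--Nash theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider divergence form operators in dimension $N\ge3$ whose measurable coefficients take values in a prescribed cone of strongly elliptic tensors. For every such cone we determine, up to its endpoints, the interval of exponents $q$ for which all these operators generate $C_0$-semigroups on $L^q$. We also determine the optimal integrability of weak solutions.

It follows that the De~Giorgi--Nash theorem holds for a cone of systems if and only if the cone is triangular. For complex scalar equations the answer is given by $p$-ellipticity up to a constant phase. In particular the known upper exponent $\frac{N}{N-2}p$ is optimal for every $p$, even for isotropic coefficients. The method also gives unbounded finite-energy solutions in isotropic linear elasticity, for every Poisson ratio.
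\end{abstract}

\section{Introduction and main results}\label{s:intro}

This paper is about the operators
\[
  \cL=-\div(\cA\nabla)
\]
on a non-empty open set $\Omega\subseteq\R^N$, $N\ge3$. The bounded measurable coefficient $\cA$ is a complex matrix or, more generally, the tensor of an elliptic system. Suppose that the possible values of $\cA$ are known up to a positive scalar factor. We find the exponents $q$ for which this information forces the semigroup generated by $-\cL$ to act on $L^q$.

For real scalar equations there is no restriction on $q$. Weak solutions are H\"older continuous by the theorem of De~Giorgi and Nash \cite{DG1,Na}, and the heat kernel has Gaussian bounds \cite{Ar}. Systems can have unbounded solutions \cite{DG2}, and so can complex scalar equations; see \cite{MNP} for $N\ge5$ and \cite{Fr} for $N\ge3$. The consequences for semigroups were drawn in \cite{ACT,Da,HMM}: if nothing but ellipticity is assumed, then the interval $[\frac{2N}{N+2},\frac{2N}{N-2}]$ cannot be enlarged.

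Between these two extremes there is a well developed theory of sufficient conditions. Let $\cA=\cA_0+i\cA_1$, with $\cA_1$ symmetric and $|\ip{\cA_1\xi}{\xi}|\le\alpha\ip{\cA_0\xi}{\xi}$ for real $\xi$. Cialdea and Maz'ya \cite{CM} identified
\begin{equation}\label{e:CM}
  \alpha|p-2|\le2\sqrt{p-1}
\end{equation}
as the condition for $L^p$-dissipativity. Ter~Elst, Liskevich, Sobol and Vogt \cite{ELSV}, who also admit singular lower-order terms, proved that \eqref{e:CM} yields a contraction semigroup on $L^p$. For $p\ge2$ they extended this semigroup to all $L^q$ with
\begin{equation}\label{e:range}
  \bigl(\tfrac{N}{N-2}p\bigr)'<q<\tfrac{N}{N-2}p .
\end{equation}
The notion of $p$-ellipticity \cite{CD,DP} covers general complex matrices. Under this condition the range \eqref{e:range} was obtained in \cite{Eg,EHRT}, and local estimates for solutions were obtained in \cite{DP}. Versions for systems were proposed in \cite{DLP}.

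All these results come from testing the equation with $|u|^{p-2}u$ and applying the Sobolev inequality once. The necessity of \eqref{e:CM} proved in \cite{CM} concerns dissipativity, and says nothing about the existence of the semigroup. Whether the range \eqref{e:range} is optimal for $p$-elliptic matrices is posed as an open question in \cite[Section~1.1]{Eg}.

We show that the testing method gives the exact answer for every cone of coefficients, provided that $|u|^{p-2}u$ is replaced with an arbitrary homogeneous function of $u$. If no such function is available, then a duality argument produces a self-similar electrical network with growing voltages. We turn this network into a singular solution.

\medskip

We now fix the setting. Let $m\ge1$, and let $\ip{\cdot}{\cdot}$ be the Euclidean inner product on $\R^m$ or $\R^{m\times N}$. A \emph{tensor} is a linear map $A$ on $\R^{m\times N}$. It is described by matrices $A^{\alpha\beta}\in\R^{m\times m}$ through $\ip{A\xi}{\eta}=\sum_{\alpha,\beta}\ip{A^{\alpha\beta}\xi_\beta}{\eta_\alpha}$, where $\xi_1,\dots,\xi_N$ are the columns of $\xi$. Our basic assumption is that
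\begin{enumerate}[label=(\Roman*)]
\item\label{A1} $\cK$ is a non-empty compact set of tensors, and there is a $\lambda>0$ with $\ip{A\xi}{\xi}\ge\lambda|\xi|^2$ for all $A\in\cK$ and $\xi\in\R^{m\times N}$.
\end{enumerate}
Let $\cK^*$ be the set of adjoints of the elements of $\cK$. We denote by $\fA(\cK)$ the set of all coefficients
\[
  \cA(x)=c(x)A(x),
\]
where $A\colon\R^N\to\cK$ and $c\colon\R^N\to(0,\infty)$ are measurable and $c,1/c\in L^\infty$. A \emph{weak solution} in an open set is an $\R^m$-valued function $u\in W^{1,2}_\loc$ with $\div(\cA\nabla u)=0$ in the sense of distributions. We let $\cL$ be the operator in $L^2(\Omega)$ associated with the form $\int_\Omega\ip{\cA\nabla u}{\nabla v}$ on $W^{1,2}_0(\Omega)$, and we put $S(t)=e^{-t\cL}$. Analyticity refers to the complexification. Throughout, $\theta:=\frac{N}{N-2}$.

\begin{definition}\label{d:test}
Let $p\in[2,\infty)$. A \emph{test map of order $p$} for $\cK$ is a map $F\in C^1(\R^m\setminus\{0\};\R^m)$, positively homogeneous of degree $p-1$, whose Jacobian matrix satisfies
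\[
  \ip{A\xi}{F'(z)\xi}>0\qquad\text{for all }A\in\cK,\ z\ne0,\ \xi\ne0 .
\]
We write $p(\cK)$ for the supremum of the orders of all test maps, and we set
\[
  p_{\max}:=\tfrac{N}{N-2}\,p(\cK),\qquad p_{\min}:=\bigl(\tfrac{N}{N-2}\,p(\cK^*)\bigr)'.
\]
\end{definition}

Since $|z|^{p-2}z$ is a test map for $p$ close to $2$, one has $p(\cK)\in(2,\infty]$. The main result is as follows.

\begin{theorem}\label{t:main}
Suppose that \ref{A1} holds.
\begin{enumerate}[label=\upshape(\alph*)]
\item Let $\cA\in\fA(\cK)$. Then $S$ extrapolates to an analytic $C_0$-semigroup on $L^q$ for all $q\in(p_{\min},p_{\max})$. Every weak solution lies in $L^q_\loc$ for all $q<p_{\max}$.
\item For every $q\in(p_{\max},\infty)$ there are an $\cA\in\fA(\cK)$ and a weak solution $u\in W^{1,2}(B(0,1))$ that is not $q$-integrable in any neighbourhood of $0$.
\item For every $q\in(1,\infty)\setminus[p_{\min},p_{\max}]$ there is an $\cA\in\fA(\cK)$ for which $S$ does not extrapolate to a $C_0$-semigroup on $L^q$.
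\end{enumerate}
In {\upshape(b)} and {\upshape(c)} the coefficient $\cA$ takes only finitely many values.
\end{theorem}

We call $\cK$ \emph{triangular} if there is an invertible $M\in\R^{m\times m}$ such that $M^\top A^{\alpha\beta}M$ is upper triangular for all $A\in\cK$ and all $\alpha,\beta$. A triangular system can be solved one real scalar equation at a time, and it is known that the De~Giorgi--Nash theorem carries over to it; cf.\ \cite{GR}. Our second result says that the theorem extends to no other cone.

\begin{theorem}\label{t:converse}
Suppose that \ref{A1} holds. Then the following are equivalent.
\begin{enumerate}[label=\upshape(\roman*),itemsep=0pt]
\item $\cK$ is triangular.
\item For every $\cA\in\fA(\cK)$, all weak solutions are locally H\"older continuous.
\item For every $\cA\in\fA(\cK)$, all weak solutions are locally bounded.
\item For every $\cA\in\fA(\cK)$ and $q\in(1,\infty)$, $S$ extrapolates to a $C_0$-semigroup on $L^q$.
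\item $p(\cK)=\infty$.
\end{enumerate}
\end{theorem}

The set $\cK$ may be a single point. Thus for \emph{every} constant strongly elliptic tensor $A$ that is not triangular, there is a scalar function $c$, bounded above and away from zero, for which $\div(cA\nabla u)=0$ has an unbounded weak solution.

Complex scalar equations are included by identifying $\C$ with $\R^2$. A matrix $A\in\C^{N\times N}$ is \emph{$p$-elliptic} \cite{CD,DP} if
\[
  \RRe\bigl(A\xi\cdot\overline{(\xi+(p-2)\RRe\xi)}\bigr)>0\qquad\text{for all }\xi\in\C^N\setminus\{0\}.
\]

\begin{theorem}\label{t:complex}
Let $\cK\subseteq\C^{N\times N}$ be a non-empty compact set of $2$-elliptic matrices. Then
\[
  p(\cK)=\sup\bigl\{p\ge2:\ \text{there is a $\psi\in\R$ such that $e^{i\psi}A$ is $p$-elliptic for all $A\in\cK$}\bigr\}.
\]
If $\cK$ is invariant under complex conjugation, then one may take $\psi=0$. Moreover, $p(\cK)=\infty$ if and only if $e^{i\psi}\cK\subseteq\R^{N\times N}$ for some $\psi\in\R$.
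\end{theorem}

\begin{remark}\label{r:main}
(a) Let $0<\varphi<\frac\pi2$ and $\cK=\{e^{i\varphi}I,e^{-i\varphi}I\}$. These matrices are $p$-elliptic precisely if $|1-\frac2p|<\cos\varphi$. Hence for the isotropic equation $\div(a\nabla u)=0$ with $|\arg a|\le\varphi$ the optimal exponent is
\[
  p_{\max}=\frac{N}{N-2}\cdot\frac{2}{1-\cos\varphi}\,.
\]
This answers the question in \cite{Eg}. It also shows that the interval of \cite{ELSV} is optimal for every $\alpha=\tan\varphi$, with no lower-order terms. Solutions can be unbounded however small $\varphi$ is.

(b) Theorem~\ref{t:main} makes no assertion at the two endpoints. The ratio $\sup c/\inf c$ in our examples is finite but large. This is unavoidable, since H\"older continuity is stable under small $L^\infty$-perturbations of real or constant coefficients \cite{Au1}.
\end{remark}

The construction also works in linear elasticity. There \ref{A1} is replaced with
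\begin{enumerate}[label=(\Roman*),start=2]
\item\label{A2} $m=N$ and $\cK=\{A\}$, where $\ip{A\xi}{\eta}=\ip{A\xi^{\rm s}}{\eta^{\rm s}}$ and $\ip{A\xi}{\xi}\ge\lambda|\xi^{\rm s}|^2$ for some $\lambda>0$. Here $\xi^{\rm s}=\frac12(\xi+\xi^\top)$.
\end{enumerate}

\begin{theorem}\label{t:elastic}
Suppose that \ref{A2} holds. Then parts {\upshape(b)} and {\upshape(c)} of Theorem~\ref{t:main} are valid with $p_{\min}=\frac{2N}{N+2}$ and $p_{\max}=\frac{2N}{N-2}$.
\end{theorem}

This applies to an isotropic body with any constant Poisson ratio in $(-1,\frac12)$ in dimension three. Unbounded solutions for certain anisotropic bodies go back to \cite{NS}. In contrast, the system $\operatorname{curl}(a\operatorname{curl}u)-\nabla(b\div u)=0$ has H\"older continuous solutions \cite{KK}, although for constant $a,b$ it is the Lam\'e system.

The use of thin, highly conducting wires to imitate networks in three dimensions is familiar from the theory of composites; see \cite{MC,CS1,CS2,MS}. We use this idea, but none of the results of those papers. What we add is the duality between test maps and self-similar networks, and an exact realization of these networks at finite contrast.

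In Section~\ref{s:test} we study test maps and prove Theorem~\ref{t:main}(a). The networks are constructed in Section~\ref{s:networks} and converted into singular solutions in Section~\ref{s:singular}. Section~\ref{s:proofs} completes the proofs and gives two examples.

\section{Test maps and extension of the interval}\label{s:test}

In this section we assume \ref{A1}, unless stated otherwise. We use the closed convex cone
\[
  \cC:=\bigl\{H\in\R^{m\times m}:\ \ip{A\xi}{H\xi}\ge0\text{ for all }A\in\cK,\ \xi\in\R^{m\times N}\bigr\}.
\]
A general test map cannot be truncated by a scalar cut-off without violating the condition $F'\in\cC$. We use the Yosida approximation instead.

\begin{lemma}\label{l:trunc}
Let $2<q<p$. Let $F\colon\R^m\to\R^m$ be locally Lipschitz and positively homogeneous of degree $p-1$. Assume that there is a $\kappa>0$ such that
\begin{equation}\label{e:weak}
  F'(z)\in\cC\quad\text{and}\quad|F'(z)\zeta|\ge\kappa|z|^{p-2}|\zeta|\qquad\text{for a.e.\ $z$ and all $\zeta\in\R^m$}.
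\end{equation}
Then there are $C>0$ and locally Lipschitz maps $F_T$, $0<T\le\infty$, with $F_T(0)=0$ and
\begin{equation}\label{e:FT}
  \|F_T'(y)\|\le C(|y|\wedge T)^{q-2},\qquad
  \ip{A\xi}{F_T'(y)\xi}\ge C^{-1}(|y|\wedge T)^{q-2}|\xi|^2
\end{equation}
for a.e.\ $y$, all $A\in\cK$ and all $\xi$. They are of class $C^1$ if $F$ is. Moreover, $\cK$ has a test map of order $q$.
\end{lemma}

\begin{proof}
Fix $A\in\cK$ and put $G(z)=z+F(z)$. Taking $\xi$ with one non-zero column, we see that $\ip{A^{11}\zeta}{H\zeta}\ge0$ for $H\in\cC$. Hence
\[
  \ip{A^{11}(z-\tilde z)}{G(z)-G(\tilde z)}\ge\lambda|z-\tilde z|^2 .
\]
So $(A^{11})^\top G$ is continuous and strongly monotone, and $G$ is a bijection with Lipschitz inverse. Set $\Psi(y)=y-G^{-1}(y)$. For a.e.\ $y=G(z)$ we have $\Psi'(y)=H(I+H)^{-1}$ with $H=F'(z)$. Since $|z|\le C|y|$, this gives
\[
  \|\Psi'(y)\|\le C\bigl(|y|^{p-2}\wedge1\bigr).
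\]
Given $\xi$, write $\xi=(I+H)\eta$. Then for all $A\in\cK$
\[
  \ip{A\xi}{\Psi'(y)\xi}=\ip{A\eta}{H\eta}+\ip{AH\eta}{H\eta}\ge\lambda|H\eta|^2 .
\]
If $|y|\ge1$, then $|z|$ is bounded below, so $|\xi|\le C|H\eta|$ by \eqref{e:weak}. Thus $\ip{A\xi}{\Psi'(y)\xi}$ is non-negative for a.e.\ $y$, and it is at least $C^{-1}|\xi|^2$ if $|y|\ge1$. Define
\[
  F_T(y)=\int_0^Tt^{q-2}\Psi(y/t)\,dt,\qquad\text{so that}\qquad F_T'(y)=\int_0^Tt^{q-3}\Psi'(y/t)\,dt .
\]
Splitting the integral at $t=|y|\wedge T$ gives \eqref{e:FT}. The $C^1$ assertion follows by dominated convergence.

The map $F_\infty$ is positively homogeneous of degree $q-1$. Let $\rho\ge0$ be a standard mollifier. Then $z\mapsto\int F_\infty(z+h|z|y)\rho(y)\,dy$ has the same homogeneity and is smooth for $z\ne0$. Its Jacobian at a unit vector $z$ is $\int F_\infty'(z+hy)(I+hyz^\top)\rho(y)\,dy$. By \eqref{e:FT} it is a test map for small $h>0$.
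\end{proof}

A test map of order $p>2$, extended by $F(0)=0$, is of class $C^1$ and satisfies \eqref{e:weak}. Hence there are test maps of all orders in $[2,p(\cK))$.

For $s\in[2,\infty)$ consider the estimate
\begin{equation}\tag{$H_s$}
  \|S(t)\|_{2\to s}\le Ct^{-\frac N2(\frac12-\frac1s)}\qquad(0<t\le1).
\end{equation}
The next lemma collects standard facts (cf.\ \cite{Au2}); we recall the arguments.

\begin{lemma}\label{l:standard}
Assume \ref{A1} or \ref{A2}, and let $\cA\in\fA(\cK)$ and $2<s<\infty$.
\begin{enumerate}[label=\upshape(\alph*),itemsep=0pt]
\item If $S$ extrapolates to a $C_0$-semigroup on $L^s$, then $(H_s)$ holds.
\item Suppose that $(H_s)$ holds, and let $2\le r<s$. Then $(H_r)$ holds, $S$ extrapolates to an analytic $C_0$-semigroup on $L^r$, and weak solutions in open subsets of $\Omega$ lie in $L^r_\loc$.
\end{enumerate}
\end{lemma}

\begin{proof}
In both cases $\int\ip{\cA\nabla u}{\nabla u}\ge C^{-1}\|\nabla u\|_2^2$ on $W^{1,2}_0$; under \ref{A2} this is Korn's inequality.

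(a) Let $f\in L^2\cap L^{s'}$ with $\|f\|_{s'}=1$. Put $\phi(t)=\|S(t)^*f\|_2^2$ and $\gamma=N(\frac12-\frac1s)$. Since $\|S(t)^*f\|_{s'}\le C$ for $t\le1$, the Gagliardo--Nirenberg inequality gives $\phi^{1+1/\gamma}\le-C\phi'$ on $(0,1]$. Hence $\phi(t)\le Ct^{-\gamma}$, which is dual to $(H_s)$.

(b) Let $T(t)$ be either $S(t)$ or $\sqrt t\,S(t)\div$. By Davies' exponential perturbation argument, $\|1_ET(t)1_{E'}\|_{2\to2}\le Ce^{-d(E,E')^2/(Ct)}$ for all measurable $E,E'$. By the semigroup law, both families satisfy the bound in $(H_s)$. Interpolation yields
\begin{equation}\label{e:offdiag}
  \|1_ET(t)1_{E'}\|_{2\to r}\le Ct^{-\frac N2(\frac12-\frac1r)}e^{-d(E,E')^2/(Ct)}\qquad(0<t\le1).
\end{equation}
This includes $(H_r)$. Decomposing $\R^N$ into cubes of side $\sqrt t$ and using the inequalities of H\"older and Young, we obtain $\sup_{t\le1}\|S(t)\|_{r\to r}<\infty$. As $r<s$ is arbitrary, strong continuity and analyticity follow by interpolation with $L^2$.

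Finally, let $u$ be a weak solution, and let $\chi$ be a cut-off function equal to $1$ near a compact set $E$. Then $-\div(\cA\nabla(\chi u))=f+\div g$ with $f,g\in L^2$ vanishing near $E$. Therefore
\[
  \chi u=S(1)(\chi u)+\int_0^1S(t)(f+\div g)\,dt,
\]
and \eqref{e:offdiag} shows that $u\in L^r(E)$.
\end{proof}

The next argument follows \cite[Section~5]{ELSV}, with $F_T(u)$ in place of $|u|^{q-2}u$.

\begin{proof}[Proof of Theorem~\ref{t:main}(a)]
Let $2\le q<p(\cK)$ and assume $(H_q)$. We prove $(H_{\theta q})$. Choose $C^1$ maps $F_T$ satisfying \eqref{e:FT}; for $q=2$ take the identity. Let $f\in L^2$ be real, $0<t\le1$ and $u=S(t)f$. For $T<\infty$ we have $F_T(u)\in W^{1,2}_0$, so
\[
  \int(|u|\wedge T)^{q-2}|\nabla u|^2\le C\int\ip{\cL u}{F_T(u)}\le C\|\cL u\|_q\|u\|_q^{q-1}.
\]
We apply the Sobolev inequality to $|u|(|u|\wedge T)^{q/2-1}$ and let $T\to\infty$. Since $\cL u=S(\frac t2)\cL S(\frac t2)f$, we obtain
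\[
  \|u\|_{\theta q}^q\le C\|\cL u\|_q\|u\|_q^{q-1}\le Ct^{-1}\bigl(t^{-\frac N2(\frac12-\frac1q)}\|f\|_2\bigr)^q .
\]
This is $(H_{\theta q})$. Starting from $(H_2)$ and iterating, we get $(H_s)$ for all $s\in[2,p_{\max})$. Lemma~\ref{l:standard}(b) now gives the assertions for $q\ge2$; for weak solutions we take $\Omega=\R^N$. The semigroup assertion for $q<2$ follows by duality.
\end{proof}

We next reduce the study of $p(\cK)$ to the irreducible case. Let $M$ be invertible. Replacing the forms $\ip{A\xi}{\eta}$ with $\ip{AM\xi}{M\eta}$ changes solutions $u$ into $M^{-1}u$ and test maps $F$ into $M^{-1}F(M\,\cdot)$. We call $\cK$ \emph{reducible} if, after such a change, $\R^m=\R^{m_1}\times\R^{m_2}$ with $m_1,m_2\ge1$ and
\begin{equation}\label{e:block}
  \ip{A\xi}{\eta}=\ip{A_1\xi^1}{\eta^1}+\ip{A_2\xi^2}{\eta^2}+\ip{A_{12}\xi^2}{\eta^1}\qquad(A\in\cK).
\end{equation}
The sets $\cK_i=\{A_i:A\in\cK\}$ then satisfy \ref{A1}.

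\begin{lemma}\label{l:block}
If \eqref{e:block} holds, then $p(\cK)\ge p(\cK_1)\wedge p(\cK_2)$.
\end{lemma}

\begin{proof}
Let $2<q<p(\cK_1)\wedge p(\cK_2)$, and let $F_i$ be a test map of order $q$ for $\cK_i$. Let $A^{(\tau)}$ be the tensor obtained from $A$ by replacing $A_{12}$ with $\tau A_{12}$. On the compact set where $A\in\cK$ and $|z|=|\xi|=1$, consider the continuous functions
\[
  f=\sum_{i=1}^2\ip{A_i\xi^i}{F_i'(z^i)\xi^i},\qquad g=\ip{A^{(0)}\xi}{\xi+(q-2)zz^\top\xi}.
\]
We have $f\ge0$. If $f=0$, then for each $i$ either $z^i=0$ or $\xi^i=0$; so $z^\top\xi=0$ and $g\ge\lambda$. Hence $f+\eps g>0$ for some $\eps>0$. This means that
\[
  F(z)=\bigl(F_1(z^1),F_2(z^2)\bigr)+\eps|z|^{q-2}z
\]
is a test map for $\{A^{(\tau)}:A\in\cK\}$ when $\tau=0$. By compactness the same holds for some $\tau>0$. With $Mz=(\tau z^1,z^2)$ we have $\ip{A\xi}{M\eta}=\ip{A^{(\tau)}M\xi}{\eta}$. Therefore $z\mapsto MF(Mz)$ is a test map for $\cK$.
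\end{proof}

In the irreducible case test maps have bounded distortion. Compare \cite{Ko} for the quasiconformality of monotone maps.

\begin{lemma}\label{l:irred}
Let $\cK$ be irreducible and $m\ge2$. Then there is a $\sigma>0$ such that
\begin{equation}\label{e:sigma}
  |H\zeta|\ge\sigma\|H\|\,|\zeta|\qquad(H\in\cC,\ \zeta\in\R^m).
\end{equation}
Moreover, $p(\cK)<\infty$.
\end{lemma}

\begin{proof}
Suppose that $H\in\cC$ is non-zero and singular. If the columns of $\xi$ lie in $\ker H$, then $\ip{A(t\xi+\eta)}{H\eta}\ge0$ for all $t\in\R$ and all $\eta$. Hence $\ip{A\xi}{H\eta}=0$. By ellipticity, $\ker H\cap\operatorname{ran}H=\{0\}$. So $\R^m=\ker H\oplus\operatorname{ran}H$, and \eqref{e:block} holds in an adapted basis, a contradiction. Thus all non-zero elements of $\cC$ are invertible, and \eqref{e:sigma} follows by compactness.

Let $F$ be a test map of order $p>2$. Then $(A^{11})^\top F$ is strictly monotone, so $F$ is injective. Euler's identity $F'(z)z=(p-1)F(z)$ and \eqref{e:sigma} give
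\[
  \frac{|\det F'(z)|}{|F(z)|^m}\ge\frac{\sigma^m(p-1)^m}{|z|^m}\,.
\]
There are $a,b>0$ such that $F$ maps $\{1<|z|<r\}$ into $\{a<|y|<br^{p-1}\}$ for all $r>1$. Integrating and changing variables, we obtain
\[
  \sigma^m(p-1)^m\log r\le(p-1)\log r+\log(b/a).
\]
Letting $r\to\infty$ yields $(p-1)^{m-1}\le\sigma^{-m}$.
\end{proof}

\section{Construction of networks}\label{s:networks}

In this section and the next we assume \ref{A1} or \ref{A2}. Under \ref{A1} let $\cR$ be the space of constant maps $\R^N\to\R^m$, which we identify with $\R^m$. Under \ref{A2} let $\cR$ be the space of maps $x\mapsto a+Wx$ with $W$ skew-symmetric.

Let $A\in\cK$, and let $G$ be a bounded connected Lipschitz domain. The form $\int_G\ip{A\nabla u}{\nabla v}$ vanishes if $u$ or $v$ lies in $\cR$. By the inequality of Poincar\'e or Korn it is coercive on $W^{1,2}(G)/\cR$. If $G$ is a ball, it is also coercive on the functions with zero trace on a given spherical cap. Caps are always closed proper subsets of the sphere with non-empty relative interior.

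A \emph{device} $\cD$ consists of a tensor $A\in\cK$, a ball $B=B(x_0,r)$, pairwise disjoint caps $E_1,\dots,E_n\subseteq\partial B$ and \emph{values} $z_1,\dots,z_n\in\cR$. Its \emph{potential} is the unique $u_\cD\in W^{1,2}(B)$ such that $u_\cD=z_l$ on $E_l$ for all $l$, and $\int_B\ip{A\nabla u_\cD}{\nabla v}=0$ for all $v\in W^{1,2}(B)$ vanishing on the caps. For an $\cR$-valued map $F$ defined at $z_1,\dots,z_n$ we set
\[
  \cD[F]:=r^{2-N}\int_B\ip{A\nabla u_\cD}{\nabla v},
\]
where $v\in W^{1,2}(B)$ satisfies $v=F(z_l)$ on $E_l$ for all $l$. The choice of $v$ is immaterial.

If all $z_l$ and $F(z_l)$ are constant, then
\begin{equation}\label{e:currents}
  \cD[F]=\sum_l\ip{I_l}{F(z_l)},\qquad\text{where}\quad\sum_lI_l=0 .
\end{equation}
The \emph{currents} $I_l\in\R^m$ depend linearly on $(z_1,\dots,z_n)$. They do not change if the same vector is added to all values, or if the ball and its caps are translated or dilated. We fix one tensor and one configuration of two caps. For these, \eqref{e:currents} becomes
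\begin{equation}\label{e:Y}
  \cD[F]=\ip{Y(z_1-z_2)}{F(z_1)-F(z_2)}
\end{equation}
with a matrix $Y\in\R^{m\times m}$. Taking $v=u_\cD$ shows that $\ip{Y\zeta}{\zeta}>0$ for $\zeta\ne0$.

Now fix $p>2$, and put
\[
  R=2^{p/(N-2)},\quad\Sigma=\{x:1<|x|<R\},\quad(\delta u)(x)=2u(Rx),\quad(\delta_*v)(x)=2^{p-1}v(Rx).
\]
A \emph{node set} is a non-empty finite union $\cN$ of orbits $\{\delta^kz:k\in\Z\}$ with $z\in\cR\setminus\{0\}$. Let $\cF(\cN)$ be the finite-dimensional space of all maps $F\colon\cN\to\cR$ with $F(\delta z)=\delta_*F(z)$. Under \ref{A1} this relation reads $F(2z)=2^{p-1}F(z)$.

\begin{definition}\label{d:network}
A \emph{network of order $p$} consists of a node set $\cN$ and devices $\cD_1,\dots,\cD_J$ with values in $\cN$. The closures of their balls are required to be pairwise disjoint subsets of $\Sigma$, and
\begin{equation}\label{e:network}
  F\in\cF(\cN),\ \ \cD_j[F]\ge0\text{ for all }j\qquad\Longrightarrow\qquad F=0 .
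\end{equation}
\end{definition}

Condition \eqref{e:network} says that there is no discrete test map. The next lemma relates discrete and differentiable test maps.

\begin{lemma}\label{l:linearize}
Assume \ref{A1}. Let $F\in C^1(\R^m;\R^m)$ satisfy $\cD[F]\ge0$ for all devices $\cD$. Then $F'(z)\in\cC$ for all $z\in\R^m$.
\end{lemma}

\begin{proof}
Let $A\in\cK$, $\xi\in\R^{m\times N}$ and $H=F'(z)$, and let $B$ be the unit ball. For small $h>0$ choose a maximal $4h$-separated set $\{x_l\}\subseteq\partial B$, and put $E_l=\{x\in\partial B:|x-x_l|\le h\}$. Let $u_h$ be the potential and $I_l$ the currents for the values $\xi x_l$. The values $z+t\xi x_l$ then have the currents $tI_l$. By \eqref{e:currents},
\begin{equation}\label{e:lin}
  \sum_l\ip{I_l}{H\xi x_l}=\lim_{t\to0}t^{-2}\sum_l\ip{tI_l}{F(z+t\xi x_l)}\ge0 .
\end{equation}

We show that $\nabla u_h\to\xi$ in $L^2(B)$ as $h\to0$. Let $\chi$ be smooth, with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$, and set
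\[
  \phi_h(x)=x-\sum_l\chi\bigl(|x-x_l|/h\bigr)(x-x_l).
\]
Then $\phi_h=x_l$ on $E_l$ and $\|\nabla\phi_h-I\|_2\le Ch^{1/2}$. The function $w=u_h-\xi\phi_h$ vanishes on all caps. Apply the scaled trace and Poincar\'e inequalities on the convex sets $B\cap B(x_l,5h)$, which have bounded overlap. This gives $\|w\|_{L^2(\partial B)}\le Ch^{1/2}\|\nabla w\|_2$. By the divergence theorem, $|\int_B\nabla w|\le Ch^{1/2}\|\nabla w\|_2$. Consequently
\[
  \lambda\|\nabla w\|_2^2\le\int_B\ip{A\nabla w}{\nabla w}=-\int_B\ip{A(\xi\nabla\phi_h)}{\nabla w}\le Ch^{1/2}\|\nabla w\|_2 ,
\]
and the convergence follows.

The left-hand side of \eqref{e:lin} equals $\int_B\ip{A\nabla u_h}{H\xi\nabla\phi_h}$, which tends to $|B|\ip{A\xi}{H\xi}$.
\end{proof}

\begin{proposition}\label{p:network}
Assume \ref{A1}. Let $\cK$ be irreducible, $m\ge2$ and $p>p(\cK)$. Then there is a network of order $p$.
\end{proposition}

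\begin{proof}
Suppose there is none. We construct a map to which Lemma~\ref{l:trunc} applies. This gives $p(\cK)\ge p$, a contradiction. The balls of the devices can be moved and shrunk freely, so the only condition that can fail in Definition~\ref{d:network} is \eqref{e:network}.

\emph{Step 1: passage to the limit.}
Let $Z$ be a non-empty finite subset of $\{z\in\R^m:1\le|z|<2\}$, and let $\cN_Z=\bigcup_k2^kZ$. As $\cD$ runs through the devices with values in $\cN_Z$, the compact sets
\[
  \bigl\{F\in\cF(\cN_Z):\ \max\nolimits_Z|F|=1,\ \cD[F]\ge0\bigr\}
\]
have the finite intersection property. Let $F_Z$ lie in all of them, and choose $z_Z\in Z$ with $|F_Z(z_Z)|=1$. Extend $F_Z$ by zero to $\R^m$; then $|F_Z(z)|\le|z|^{p-1}$.

Order the sets $Z$ by inclusion. By Tychonoff's theorem there is a subnet along which $F_Z\to F$ pointwise, $z_Z\to z_*$ and $F_Z(z_Z)\to y_*$, where $|y_*|=1$. Then $|F(z)|\le|z|^{p-1}$ and $F(2z)=2^{p-1}F(z)$, and $\cD[F]\ge0$ for every device with non-zero values. In particular,
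\[
  Q(z,\tilde z):=\ip{Y(z-\tilde z)}{F(z)-F(\tilde z)}\ge0
\]
by \eqref{e:Y}. So $Y^\top F$ is monotone. It is therefore continuous a.e.\ \cite{AA}, and $F$ is measurable.

In the same way we get $\ip{Y(z_*-z)}{y_*-F(z)}\ge0$ for all $z\ne0$. Hence $F(z)\ne0$ for all non-zero $z$ in the open half-space where $\ip{Y(z_*-z)}{y_*}<0$.

Let $0\le\rho\in C_{\rm c}^\infty(\R^m)$. The currents are invariant under a common translation of the values, so $\cD[F*\rho]\ge0$ for all devices. By Lemma~\ref{l:linearize}, $(F*\rho)'$ takes values in $\cC$.

\emph{Step 2: averaging over dilations.}
For a.e.\ $z$ define $G(z)=\int_1^2t^{-p}F(tz)\,dt$. The function $t\mapsto t^{1-p}F(tz)$ is invariant under $t\mapsto2t$, so $G$ is positively homogeneous of degree $p-1$. Moreover, $G$ is locally bounded, and $(G*\rho)'$ takes values in $\cC$ for all $\rho$ as above.

Suppose that $G=0$ a.e. Since
\[
  \ip{Y(z-\tilde z)}{G(z)-G(\tilde z)}=\int_1^2t^{-p-1}Q(tz,t\tilde z)\,dt,
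\]
we then have $Q=0$ a.e. Thus for a.e.\ $(z,\tilde z)$ and all $k\in\Z$,
\[
  0=Q(2^kz,\tilde z)=2^{kp}\ip{Yz}{F(z)}-2^{k(p-1)}\ip{Y\tilde z}{F(z)}-2^k\ip{Yz}{F(\tilde z)}+\ip{Y\tilde z}{F(\tilde z)} .
\]
The exponents $p,p-1,1,0$ are distinct. Hence $\ip{Y\tilde z}{F(z)}=0$ for a.e.\ $(z,\tilde z)$, and $F=0$ a.e. This contradicts Step~1. So $G$ is not zero a.e.

\emph{Step 3: regularity.}
Let $G_h=G*\rho_h$ with standard mollifiers $\rho_h$. Differentiating the identity $G_h(tz)=t^{p-1}G_{h/t}(z)$ at $t=1$ gives
\[
  G_h'(z)z=(p-1)G_h(z)-\bigl(G*h\partial_h\rho_h\bigr)(z).
\]
The right-hand side is locally bounded, uniformly for $h\le1$. By \eqref{e:sigma}, the same is true of $G_h'$ on $\R^m\setminus\{0\}$. So $G$ has a representative that is locally Lipschitz away from $0$, and by homogeneity on all of $\R^m$. Almost everywhere we have $G'(z)\in\cC$ and $G'(z)z=(p-1)G(z)$. Using \eqref{e:sigma} again, we obtain
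\[
  (p-1)\frac{|G(z)|}{|z|}\le\|G'(z)\|\le\frac{p-1}{\sigma}\,\frac{|G(z)|}{|z|}\,.
\]
By the upper bound, $\log(|G|+\eps)$ is locally Lipschitz on the connected set $\R^m\setminus\{0\}$, uniformly in $\eps>0$. As $G\not\equiv0$, it follows that $G$ has no zero there. The lower bound and \eqref{e:sigma} now show that $G$ satisfies \eqref{e:weak}.
\end{proof}

In elasticity a node set can be written down. Its rotations act as levers.

\begin{proposition}\label{p:lever}
Assume \ref{A2}. Then there is a network of order $p$ for every $p>2$.
\end{proposition}

\begin{proof}
Put $W_{ij}x=x_ie_j-x_je_i$. Let $\cN$ be generated by the constants $\pm e_i$ and the maps $x\mapsto\pm W_{ij}(x-e_i)$, $i<j$. We claim that $F=0$ is the only element of $\cF(\cN)$ such that
\begin{equation}\label{e:pointwise}
  \ip{Y(z-\tilde z)(x)}{(F(z)-F(\tilde z))(x)}\ge0\qquad(z,\tilde z\in\cN,\ x\in\Sigma).
\end{equation}
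Replacing $z,\tilde z$ with $\delta z,\delta\tilde z$ has the effect of replacing $x$ with $Rx$ and multiplying by $2^p$. By this and by continuity, \eqref{e:pointwise} extends to all $x\in\R^N$.

Let $z(x)=W(x-e_i)$ with $W=\pm W_{ij}$, and let $a$ be one of the constants $\pm e_1,\dots,\pm e_N$. In \eqref{e:pointwise} take a zero $x$ of $z$ and $\tilde z=2^ka$. Dividing by $2^k$ and letting $k\to-\infty$ gives $\ip{Ya}{F(z)(x)}\le0$. So $F(z)\in\cR$ vanishes on $e_i+\ker W$, and hence $F(z)=\kappa z$ for some $\kappa\in\R$.

The map $\delta z-z=W((2R-1)x-e_i)$ vanishes at $x_0=e_i/(2R-1)$. At this point $z(x_0)\ne0$ and
\[
  (F(\delta z)-F(z))(x_0)=\kappa(2^{p-2}-1)z(x_0).
\]
For the pair $\delta z,z$, the left-hand side of \eqref{e:pointwise} thus has a minimum at $x_0$. Differentiating in the direction $x_0-e_i$ gives $\kappa\ip{Yz(x_0)}{z(x_0)}=0$. Hence $F(z)=0$.

Now apply \eqref{e:pointwise} to the pair $a,\delta^kz$, divide by $(2R)^k$ and let $k\to\infty$. Since both signs of $W$ occur, we find that $Y^\top F(a)(x)$ is orthogonal to all $W_{ij}x$. So the affine map $Y^\top F(a)$ sends every $x\ne0$ into $\R x$, and it is therefore a multiple $\mu I$ of the identity. Then $F(a)=\mu(Y^\top)^{-1}$ is skew-symmetric, which forces $\mu=0$. The claim is proved.

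By compactness of the unit sphere of $\cF(\cN)$, finitely many of the inequalities \eqref{e:pointwise}, say those for $(z_j,\tilde z_j,x_j)$, already force $F=0$. This property is stable under small perturbations of the linear functionals involved. So we may assume that the points $x_j\in\Sigma$ are distinct. Let $\cD_j$ be the two-cap device of \eqref{e:Y} on $B(x_j,r)$, with values $z_j,\tilde z_j$. Rescale it to the unit ball and let $r\to0$. The boundary data converge to their values at $x_j$, so $\cD_j[F]$ converges to the corresponding expression in \eqref{e:pointwise}. Hence these devices form a network for small $r$.
\end{proof}

\section{Construction of singular solutions}\label{s:singular}

We now realize each node as a wire of conductivity $1/\eps$, and we fill the unused space with a material of conductivity $\eps$. For $\eps=0$ the equation reduces to Kirchhoff's law. Condition \eqref{e:network} allows us to satisfy this law, and also to correct the error made for $\eps>0$.

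\begin{proposition}\label{p:realize}
Assume \ref{A1} or \ref{A2}, and suppose that there is a network of order $p>2$. Then there are an $\cA\in\fA(\cK)$ with finitely many values and a weak solution $u\ne0$ in $\R^N$ such that $u(x)=2u(Rx)$. This solution is not $\theta p$-integrable in any neighbourhood of $0$.
\end{proposition}

\begin{proof}
Let $\cD_j$ have tensor $A_j$, ball $B_j=B(x_j,r_j)$, caps $E_{jl}$ and values $z_{jl}$. Let $Z$ contain exactly one point of each orbit in $\cN$, and fix $A_0\in\cK$. By \eqref{e:network} and Farkas' lemma, every linear functional on $\cF(\cN)$ is a non-negative combination of the $\cD_j[\,\cdot\,]$. Applying this to $-\sum_j\cD_j[\,\cdot\,]$, we find $c_j^0>0$ with
\begin{equation}\label{e:kirchhoff}
  \sum_jc_j^0\,\cD_j[F]=0\qquad(F\in\cF(\cN)).
\end{equation}
We work in the Hilbert spaces
\[
  U=\{u\in W^{1,2}_\loc(\R^N\setminus\{0\}):\delta u=u\},\qquad
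  V=\{v\in W^{1,2}_\loc(\R^N\setminus\{0\}):\delta_*v=v\},
\]
both with the norm of $W^{1,2}(\Sigma)$. Since $2^pR^{2-N}=1$, the measure $\ip{A\nabla u}{\nabla v}\,dx$ is invariant under $x\mapsto Rx$, for all $u\in U$, $v\in V$ and every tensor $A$.

\emph{Step 1: the wires.}
Let $\eta>0$; it is fixed in Step~2. Choose $\tau>0$ so small that the balls $B_j^*=B(x_j,(1+\tau)r_j)$ have pairwise disjoint closures in $\Sigma$ and $\sum_j|B_j^*\setminus B_j|<\eta/2$. To each cap we attach the radial stub
\[
  T_{jl}=\{x_j+t(y-x_j):\ y\in E_{jl},\ 1\le t\le1+\tau\}.
\]
By Vitali's theorem there are finitely many disjoint closed balls in $\Sigma\setminus\bigcup_j\overline{B_j^*}$ that cover this set up to measure $\eta/2$. We call them fillers, and we may assume that there are at least $\#Z$ of them. Distribute the fillers among the $z\in Z$ so that each $z$ receives at least one. In addition, assign the dilated stub $R^kT_{jl}$ to $z$ whenever $z_{jl}=\delta^kz$.

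Remove from $\R^N\setminus\{0\}$ all fillers, all $\overline{B_j^*}$, and all their dilates by powers of $R$. The remaining open set is connected. Within it, join the pieces assigned to each $z$ by finitely many smooth arcs. The arcs end perpendicularly at distinct points, on the fillers or in the interior of the outer faces of the stubs. Since $N\ge3$, after a small perturbation the images of the arcs in the manifold $(\R^N\setminus\{0\})/(x\sim Rx)$ are embedded and pairwise disjoint.

Thicken the arcs to thin tubes. Let $P_z$ be the interior of the union of the pieces and tubes belonging to $z$, and put $P=\bigcup_{z,k}R^kP_z$. We have achieved the following.
\begin{itemize}[itemsep=0pt]
\item Each $P_z$ is a bounded connected Lipschitz domain.
\item The sets $R^k\overline{P_z}$, for $z\in Z$ and $k\in\Z$, are pairwise disjoint and do not contain $0$.
\item $P\cap B_j^*$ is the interior of $\bigcup_lT_{jl}$.
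\item The complement $O$ of $P\cup\bigcup_{j,k}R^kB_j$ satisfies $|O\cap\Sigma|<\eta$.
\end{itemize}
For $\eps>0$ and $c\in(0,\infty)^J$ define
\[
  \cA_{\eps,c}=\eps^{-1}A_0\ \text{ on }P,\qquad
  \cA_{\eps,c}=c_jr_j^{2-N}A_j\ \text{ on }\textstyle\bigcup_kR^kB_j,\qquad
  \cA_{\eps,c}=\eps A_0\ \text{ on }O .
\]
By dilation invariance, for $u\in U$ and $v\in V$ we have
\[
  a_{\eps,c}(u,v):=\int_\Sigma\ip{\cA_{\eps,c}\nabla u}{\nabla v}=\eps^{-1}a_P(u,v)+\sum_jc_ja_j(u,v)+\eps a_O(u,v),
\]
where
\[
  a_P=\sum_{z\in Z}\int_{P_z}\ip{A_0\nabla u}{\nabla v},\quad
  a_j=r_j^{2-N}\int_{B_j}\ip{A_j\nabla u}{\nabla v},\quad
  a_O=\int_{O\cap\Sigma}\ip{A_0\nabla u}{\nabla v}.
\]
Let $V_1$ be the closed subspace of all $v\in V$ that agree on each $P_z$ with an element $F_v(z)$ of $\cR$. Extend $F_v$ to an element of $\cF(\cN)$. Then $v=F_v(\delta^kz)$ on $R^{-k}P_z$, so $v=F_v(z_{jl})$ on $T_{jl}$. Let $V_2\subseteq V_1$ and $U_2\subseteq U$ consist of the functions that vanish outside $O$. Note that $a_P(u,\cdot)$ vanishes on $V_1$, and that $a_j(u,\cdot)$ vanishes on $V_2$.

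\emph{Step 2: three facts.}
\begin{enumerate}[label=(E\arabic*),itemsep=0pt]
\item\label{E1} Every family $w_z\in W^{1,2}(P_z)$, $z\in Z$, is the restriction of an element of $U$. The same holds for $V$.
\item\label{E2} Every family $w_j\in W^{1,2}(B_j)$ vanishing on the caps is the restriction of an element of $U$ that vanishes on $P$. The same holds for $V$.
\item\label{E3} If $\eta$ is small, then every bounded functional on $V_2$ equals $a_O(w,\cdot)$ for some $w\in U_2$.
\end{enumerate}
For \ref{E1}, extend $w_z$ to a function whose compact support avoids $0$ and all the other sets $R^k\overline{P_{z'}}$. Then sum the images under all $\delta^k$, respectively $\delta_*^k$.

For \ref{E2}, extend $w_j$ by zero to the interior of $\overline{B_j}\cup\bigcup_lT_{jl}$, which is a Lipschitz domain. Extend it further to $\R^N$, multiply by a function in $C_{\rm c}^\infty(B_j^*)$ that equals $1$ on $B_j$, and sum as before.

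For \ref{E3}, let $\psi(x)=|x|^{-\gamma}$ with $R^\gamma=2^{p-2}$. Multiplication by $\psi$ is an isomorphism from $U_2$ onto $V_2$. For $w\in U_2$ we have
\[
  a_O(w,\psi w)=\int_\Sigma\ip{A_0\nabla w}{\nabla(\psi w)}\ge C^{-1}\|w\|_{W^{1,2}(\Sigma)}^2-C\|w\|_{L^2(\Sigma)}^2 ;
\]
under \ref{A2} this uses Korn's inequality on $\Sigma$. By the inequalities of H\"older and Sobolev, $\|w\|_{L^2(\Sigma)}\le C\eta^{1/N}\|w\|_{W^{1,2}(\Sigma)}$. The constants depend only on $A_0$, $N$ and $p$. So for small $\eta$ the Lax--Milgram lemma applies. We fix such an $\eta$.

\emph{Step 3: the solution for $\eps=0$.}
Let $\Pi_0,\Pi_1,\Pi_2$ be the orthogonal projections of $V$ onto $V\ominus V_1$, $V_1\ominus V_2$ and $V_2$. Define $\Phi\colon U\times\R^J\times\R\to V'$ by
\[
  \Phi(u,c,\eps)v=a_P(u,\Pi_0v)+\sum_jc_ja_j(u,\eps\Pi_0v+\Pi_1v)+a_O(u,\eps^2\Pi_0v+\eps\Pi_1v+\Pi_2v).
\]
This map is a continuous polynomial. For $\eps>0$ we have
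\[
  \Phi(u,c,\eps)v=a_{\eps,c}(u,\eps\Pi_0v+\Pi_1v+\eps^{-1}\Pi_2v),
\]
so $\Phi(u,c,\eps)=0$ if and only if $a_{\eps,c}(u,\cdot)=0$ on $V$.

By \ref{E1} there is a $u^0\in U$ with $u^0=z$ on $P_z$ for all $z\in Z$. Then $u^0=z_{jl}$ on $E_{jl}$. By \ref{E2} we can modify $u^0$ outside $P$ so that $u^0=u_{\cD_j}$ on each $B_j$. By \ref{E3} we can modify it on $O$ so that $a_O(u^0,\cdot)=0$ on $V_2$. Now $a_P(u^0,\cdot)=0$, and
\begin{equation}\label{e:aj}
  a_j(u^0,v)=\cD_j[F_v]\qquad(v\in V_1).
\end{equation}
Together with \eqref{e:kirchhoff} this gives $\Phi(u^0,c^0,0)=0$.

\emph{Step 4: the solution for small $\eps>0$.}
We show that the derivative of $\Phi$ with respect to $(u,c)$ at $(u^0,c^0,0)$ is surjective. Given $\ell\in V'$, it suffices to find $w\in U$ and $d\in\R^J$ with
\begin{align}
  a_P(w,v)&=\ell(\Pi_0v)&&(v\in V),\label{e:s1}\\
  \textstyle\sum_jc_j^0a_j(w,v)+\sum_jd_ja_j(u^0,v)&=\ell(\Pi_1v)&&(v\in V_1),\label{e:s2}\\
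  a_O(w,v)&=\ell(v)&&(v\in V_2).\label{e:s3}
\end{align}
By \ref{E1}, restriction maps $V$ onto $\prod_zW^{1,2}(P_z)/\cR$, with kernel $V_1$. So $\ell\circ\Pi_0$ is a bounded functional on this product, where $a_P$ is coercive. The Lax--Milgram lemma and \ref{E1} give a $w\in U$ satisfying \eqref{e:s1}.

Next consider those $v\in V$ that vanish on $P$. By \ref{E2}, restriction maps them onto the space of all families in $\prod_jW^{1,2}(B_j)$ that vanish on the caps, with kernel $V_2$. On this space $\sum_jc_j^0a_j$ is coercive. By the Lax--Milgram lemma and \ref{E2}, we can therefore modify $w$ outside $P$ so that the functional
\[
  V_1\ni v\mapsto\ell(\Pi_1v)-\sum_jc_j^0a_j(w,v)
\]
is zero whenever $v=0$ on $P$. This functional then depends only on $F_v$. Hence it equals $\sum_jd_j\cD_j[F_v]$ for some $d$, and \eqref{e:s2} follows from \eqref{e:aj}. Finally, by \ref{E3} we can add an element of $U_2$ to $w$ so that \eqref{e:s3} holds. This affects neither \eqref{e:s1} nor \eqref{e:s2}.

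We apply the implicit function theorem on a complement of the kernel of the derivative. For small $\eps>0$ we obtain $(u,c)$ close to $(u^0,c^0)$ with $a_{\eps,c}(u,\cdot)=0$ on $V$. In particular, $u\ne0$ and all $c_j>0$. Put $\cA=\cA_{\eps,c}$.

\emph{Step 5: conclusion.}
Let $\phi\in C_{\rm c}^\infty(\R^N\setminus\{0\})$ and $v=\sum_k\delta_*^k\phi\in V$. A change of variables in each term gives $\int_{\R^N}\ip{\cA\nabla u}{\nabla\phi}=a_{\eps,c}(u,v)=0$. Moreover,
\[
  \int_{R^{-k}\Sigma}|\nabla u|^2=2^{(2-p)k}\int_\Sigma|\nabla u|^2,\qquad
  \int_{R^{-k}\Sigma}|u|^s=2^{(s-\theta p)k}\int_\Sigma|u|^s .
\]
Since $p>2$, both $u$ and $\nabla u$ are square integrable near $0$. A point has capacity zero, so $u$ is a weak solution in $\R^N$. Taking $s=\theta p$ gives the last assertion.
\end{proof}

\section{Proofs of the main theorems}\label{s:proofs}

\begin{proof}[Proof of Theorem~\ref{t:main}(b) and (c)]
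We prove (b) by induction on $m$. Write $q=\theta p$ with $p>p(\cK)$. If $m=1$, then $|z|^{p-2}z$ is always a test map, so $p(\cK)=\infty$ and there is nothing to prove. If $m\ge2$ and $\cK$ is irreducible, then (b) follows from Propositions~\ref{p:network} and~\ref{p:realize}.

Now assume \eqref{e:block}. By Lemma~\ref{l:block} we have $p>p(\cK_i)$ for some $i$. The induction hypothesis gives a coefficient $\cA_i\in\fA(\cK_i)$ with finitely many values and a solution $u^i$ as in (b). Choose $\cA\in\fA(\cK)$ with finitely many values whose $i$th diagonal block is $\cA_i$. If $i=1$, then $(u^1,0)$ is a weak solution for $\cA$. If $i=2$, let $u^1\in W^{1,2}_0(B(0,1))$ solve $\div(\cA_1\nabla u^1)=-\div(\cA_{12}\nabla u^2)$; then $(u^1,u^2)$ is a weak solution. In both cases the solution is not $q$-integrable near $0$.

For (c), let $p_{\max}<r<q$. By (b), after a translation and a dilation, there is a weak solution in a ball contained in $\Omega$ that is not in $L^r_\loc$. By Lemma~\ref{l:standard}, the corresponding semigroup does not extrapolate to a $C_0$-semigroup on $L^q$. For $q<p_{\min}$ we apply this to $\cK^*$ and $q'$ and take adjoints.
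\end{proof}

The lifting argument above works for every $p>p(\cK_i)$. Together with Theorem~\ref{t:main}(a) and Lemma~\ref{l:block}, it shows that \eqref{e:block} implies
\begin{equation}\label{e:min}
  p(\cK)=p(\cK_1)\wedge p(\cK_2).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{t:converse}]
We prove (i)$\Leftrightarrow$(v) by induction on $m$. Both hold if $m=1$. Let $m\ge2$. If $\cK$ is triangular, then \eqref{e:block} holds with triangular $\cK_1,\cK_2$, so $p(\cK)=\infty$ by \eqref{e:min}. Conversely, if $p(\cK)=\infty$, then $\cK$ is reducible by Lemma~\ref{l:irred}. By \eqref{e:min} and the induction hypothesis, $\cK_1$ and $\cK_2$ are triangular. Hence so is $\cK$.

If $\cK$ is triangular, then so is $\cK^*$, as one sees by reversing the order of the basis. Thus (i)$\Rightarrow$(iv) follows from Theorem~\ref{t:main}(a). The implications (iii)$\Rightarrow$(v) and (iv)$\Rightarrow$(v) follow from parts (b) and (c), and (ii)$\Rightarrow$(iii) is trivial.

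For completeness we recall the proof of (i)$\Rightarrow$(ii). In triangular coordinates the component $u^i$ solves a real scalar equation $\div(a_i\nabla u^i)=\div g_i$ with $|g_i|\le C\sum_{j>i}|\nabla u^j|$. Compare $u^i$ on a ball with the solution of the homogeneous equation having the same boundary values. The De~Giorgi--Nash theorem and Caccioppoli's inequality give a $\mu_0>0$ such that
\[
  \int_{B(x,s)}|\nabla u^i|^2\le C\Bigl(\frac sr\Bigr)^{N-2+2\mu_0}\int_{B(x,r)}|\nabla u^i|^2+C\int_{B(x,r)}|g_i|^2\qquad(s\le r).
\]
Let $0<\mu<\mu_0$. Applying Campanato's iteration lemma \cite[Chapter~III]{Gi} for $i=m,m-1,\dots,1$ in turn, we obtain $\int_{B(x,s)}|\nabla u^i|^2\le Cs^{N-2+2\mu}$, locally uniformly in $x$. By Morrey's lemma, $u\in C^\mu_\loc$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:complex}]
Here $\ip{A\xi}{\eta}=\RRe(A\xi\cdot\overline\eta)$. Let $F\colon\C\setminus\{0\}\to\C$ be a test map of order $p$. Since each $A$ is complex linear, $z\mapsto e^{-it}F(e^{it}z)$ is a test map for every $t$. So is the average over $t\in[0,2\pi]$. The average commutes with rotations and is homogeneous, so it equals
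\[
  F_\omega(z)=\omega|z|^{p-2}z
\]
for some $\omega\in\C\setminus\{0\}$. We have $F_\omega'(1)\xi=\omega(\xi+(p-2)\RRe\xi)$. Hence $F_\omega$ is a test map if and only if $\overline\omega A$ is $p$-elliptic for all $A\in\cK$. This proves the formula for $p(\cK)$.

If $\cK$ is invariant under conjugation and $F_\omega$ is a test map, then so are $F_{\overline\omega}$ and $F_{\RRe\omega}$. Taking $\xi$ real shows that $\RRe\omega>0$. So we may take $\psi=0$.

If $p(\cK)=\infty$, then $\cK$ is triangular by Theorem~\ref{t:converse}. Hence there are $\zeta_1,\zeta_2\in\C\setminus\{0\}$ with $\RRe(a\zeta_1\overline{\zeta_2})=0$ for every entry $a$ of every $A\in\cK$. So all entries lie on one real line through $0$. Conversely, let $e^{i\psi}\cK$ be real. After replacing $\psi$ with $\psi+\pi$ if necessary, it consists of real elliptic matrices, and these are $p$-elliptic for all $p$.
\end{proof}

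\begin{proof}[Proof of Theorem~\ref{t:elastic}]
Part (b) follows from Propositions~\ref{p:lever} and~\ref{p:realize}. Since $A^*$ also satisfies \ref{A2}, part (c) follows from Lemma~\ref{l:standard} as before.
\end{proof}

We finish with two examples. In the first, the exponent is computed for a classical class of systems.

\begin{example}
Let $m\ge2$ and $\Lambda>1$, and let $\cK$ consist of all symmetric tensors with spectrum in $[1,\Lambda]$. Averaging over the orthogonal group of $\R^m$ shows that it suffices to consider $F(z)=|z|^{p-2}z$. For $|z|=1$ the matrix $H=F'(z)$ is symmetric with eigenvalues $1$ and $p-1$. We have
\[
  \min_{A\in\cK}\ip{A\xi}{H\xi}=\tfrac{\Lambda+1}{2}\ip{\xi}{H\xi}-\tfrac{\Lambda-1}{2}|\xi||H\xi|,\qquad
  \min_{\xi\ne0}\frac{\ip{\xi}{H\xi}}{|\xi||H\xi|}=\frac{2\sqrt{p-1}}{p}\,.
\]
Hence, for symmetric systems whose \emph{pointwise} ratio of eigenvalues is at most $\Lambda$, the optimal exponent is
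\[
  p_{\max}=\frac{2N}{N-2}\cdot\frac{\Lambda+1}{(\sqrt\Lambda-1)^2}\,.
\]
\end{example}

In the second example the real part of the coefficient is allowed to be strongly anisotropic. The optimality of \eqref{e:range} under \eqref{e:CM} can then be checked in closed form.

\begin{example}
Let $p>2$ and $\alpha(p-2)>2\sqrt{p-1}$. Put $a=\frac{N-2}{p}$, $\beta=\frac12\alpha a(p-2)$ and $\eps=\frac{\beta^2-(p-1)a^2}{N-1}>0$. With $\nu=x/|x|$ and $k=(-x_2,x_1,0,\dots,0)/|x|$, define
\[
  \cA_0=\nu\nu^\top+\beta^2kk^\top+\eps(I-\nu\nu^\top),\qquad\cA_1=-\alpha\beta(\nu k^\top+k\nu^\top).
\]
Then $\cA=\cA_0+i\cA_1$ is uniformly elliptic, and $|\ip{\cA_1\xi}{\xi}|\le\alpha\ip{\cA_0\xi}{\xi}$ for real $\xi$. The function $u=|x|^{-a-1}(x_1+ix_2)$ satisfies $\nu\cdot\nabla u=-au/|x|$ and $k\cdot\nabla u=iu/|x|$. It follows that
\[
  \div(\cA\nabla u)=\bigl((\alpha\beta-a)(N-2-a)-\beta^2-\alpha\beta a-\eps(N-1)\bigr)\frac{u}{|x|^2}=0 .
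\]
Thus $u$ is a weak solution in $\R^N$, and $u\notin L^{\theta p}_\loc$.
\end{example}

\end{document}
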